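\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{mcor}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Positive flag curvature on products of spheres]{Positive Flag Curvature on Products of Spheres and the Sign of the Euler Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth, strongly convex Finsler metrics of positive flag curvature on $S^n\times S^n$ for every $n\ge2$. For odd $n$ the Euler characteristic vanishes, so the Finsler form of Hopf's sign conjecture is false in the dimensions $6,10,14,\dots$. The metrics are nonreversible. They come from a metric of nonnegative curvature by a perturbation built from the Hilbert transform along its geodesic flow.
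\end{abstract}

\tableofcontents

\section*{Introduction}

Chern's formula \cite{Chern1} writes the Euler characteristic of a closed oriented Riemannian manifold of even dimension as the integral of a polynomial in the curvature. One of the oldest questions attached to it is Hopf's: does positive curvature force $\chi(M)>0$? In dimension four the integrand itself is positive \cite{Chern2}, but in dimension six it need not be \cite{Ge}. A companion question of Hopf asks whether a product of spheres can have positive curvature.

Gauss-Bonnet-Chern formulae for Finsler manifolds go back to Lichnerowicz \cite{Li} and Bao-Chern \cite{BC}. Feng and Li \cite{FL} obtained a formula
\[
\chi(M)=\int_M e(TM,\nabla^{\rm Ch})
\]
for all closed oriented Finsler manifolds of even dimension, with an integrand made from the Chern connection alone. It is then natural to ask whether positive \emph{flag} curvature makes this integral positive. In dimensions two and four it does, because the fundamental group is finite by the Bonnet-Myers theorem \cite{BCS}. It also does for homogeneous metrics, by the classification of Xu, Deng, Huang and Hu \cite{XDHH}. On $S^3\times S^3$, Xu and Deng \cite{XD} found metrics with the weaker property that each tangent plane contains \emph{some} flagpole of positive curvature.

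We show that the answer in general is negative. Finsler metrics are assumed to be smooth off the zero section, positively homogeneous and strongly convex.

\begin{theo}\label{main}
For every $n\ge2$, the manifold $S^n\times S^n$ admits a Finsler metric of positive flag curvature. On the unit sphere bundle, this metric can be taken arbitrarily $C^2$-close to the product of the round metrics.
\end{theo}

\begin{mcor}
In each dimension $4k+2\ge6$ there is a closed simply connected Finsler manifold with positive flag curvature and $\chi(M)=0$. In these dimensions positive flag curvature therefore does not imply the positivity of $e(TM,\nabla^{\rm Ch})$, or of any other integrand for $\chi(M)$.
\end{mcor}

We start from Cheeger's deformation \cite{Ch} of the product metric along the diagonal action of $SO(n+1)$, studied for $n=2$ by M\"uter \cite{Mu}. Its planes of zero curvature are tangent to flat tori. As in the Riemannian case \cite{Be,BDS}, the first variation of the curvature has mean zero on each torus, so one must go to higher order. A Riemannian perturbation of this metric on $S^2\times S^2$ has recently been announced by Brendle and Hung \cite{BH}. Nothing from that work is used here.

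Our new tool is available only for Finsler metrics. Let $D$ generate the geodesic flow and let $\psi$ be a function on the manifold. The Hamiltonian flow of $D\psi$ comes from diffeomorphisms and does not change the geometry. We use the flow of its Hilbert transform $|D|\psi$ instead. The first variation then still vanishes on the tori, and the mean of the second variation is bounded below by a sum of terms
\[
\frac{(\alpha^2-\nu^2)^3}{4\alpha^2}\,|\sigma_\nu|^2,\qquad |\nu|<|\alpha|,
\]
where $\alpha^2$ is a normal curvature and $\nu$ is a frequency of $\psi$. Every term is nonnegative. The function $|D|\psi$ has corners where a frequency vanishes, and we round them off at the scale $\ep^{2/3}$, where $\ep$ is the size of the perturbation.

Section 1 expresses the flag curvature in Hamiltonian terms. Section 2 describes Cheeger's metric and its flat tori. Section 3 computes the second variation, and Section 4 treats the corners. Theorem \ref{main} is proved in Section 5.

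\section{The flag curvature of a perturbed Hamiltonian}

\subsection{The Jacobi equation}
We describe a Finsler metric on a manifold $N$ by its Hamiltonian $H$. This is a positive function on $T^*N\setminus0$, homogeneous of degree two, with positive definite fibre Hessian. Along an orbit, choose symplectic coordinates $(Q,P)$ on the tangent spaces of $T^*N$ in which the vertical space is $\{Q=0\}$. The linearized flow has the form
\begin{equation}\label{lin}
Q'=AP+CQ,\qquad P'=-rQ-C^TP,
\end{equation}
where $A$ is the inverse of the fundamental tensor and $r$ is symmetric. The following formula belongs to the theory of Jacobi curves (cf. \cite{AZ}).

\begin{lem}\label{jac}
Put $\Sigma=CA+AC^T-A'$ and
\begin{equation}\label{K}
\cK=ArA-\tfrac34\Sigma A^{-1}\Sigma-\tfrac12\left(\Sigma'-C\Sigma-\Sigma C^T\right).
\end{equation}
If the vertical vector $P$ is not radial, then $\cK(P,P)$ is a positive multiple of the flag curvature with pole $\partial_pH$ and transverse edge $AP$.
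\end{lem}

\begin{proof}
Solve $T'=(C-\frac12\Sigma A^{-1})T$ with $TT^T=A$ at one time. Then $TT^T=A$ at all times. Put $Q=TY$ and $\Theta=\frac12T^{-1}\Sigma T^{-T}$. The system \eqref{lin} becomes $T^TP=Y'-\Theta Y$ and
\[
Y''+\mathcal RY=0,\qquad \mathcal R=T^TrT-\Theta^2-\Theta'.
\]
The frame $T$ is orthonormal for the fundamental tensor, and in this frame the Jacobi equation has no first order term. So the frame is parallel and $\mathcal R$ is the Riemann curvature. Finally, $T\mathcal RT^T=\cK$.
\end{proof}

\subsection{Perturbations of a symmetric space}
Let $N$ be a compact symmetric space and identify $T^*N$ with $TN$. Put $E=\frac12|p|^2$. Let $D$ be the derivative along the geodesic flow, acting covariantly on tensors. The Jacobi operator $R={\rm Rm}(\cdot,p)p$ satisfies $DR=0$. We write $(J,P)$ for the horizontal and vertical parts of a tangent vector to $TN$, and $\nabla^h,\nabla^v$ for the corresponding derivatives. The Hamiltonian field of a function $h$ is denoted by $X_h$.

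The linearized flow of $h$ is $J'=c[h]P+d[h]J$, $P'=-r[h]J-d[h]^TP$, where
\[
c[h]=\nabla^v\nabla^vh,\quad d[h]=\nabla^h\nabla^vh,\quad
r[h](J,J)=\nabla^h\nabla^hh(J,J)+\la{\rm Rm}(J,\nabla^vh)p,J\ra .
\]

Let $u$ be homogeneous of degree one, with Hamiltonian flow $\Phi_\ep$, and let $h,h_2$ be homogeneous of degree two. We consider the families
\begin{equation}\label{fam}
H_\ep=(E+\ep h+\ep^2h_2)\circ\Phi_\ep,\qquad
\dot H:=\partial_\ep H_\ep|_{\ep=0}=h-Du .
\end{equation}
We compute the curvature of $H_\ep$ at $\Phi_\ep^{-1}(p)$ by transporting everything to $p$. There the Hamiltonian is $E+\ep h+\ep^2h_2$, with coefficients $c,d,r$. The vertical space becomes a graph $J=SP$, where $S=\ep S_1+O(\ep^2)$ and $S_1=\nabla^v\nabla^vu$. With $Q=J-SP$ we obtain \eqref{lin} with
\begin{equation}\label{AC}
A=c+dS+Sd^T+SrS-S',\qquad C=d+Sr,
\end{equation}
where the prime is $D+\ep X_h+\ep^2X_{h_2}$. Subscripts $1,2$ will denote the coefficients of $\ep,\ep^2$. Thus
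\[
A_1=c[h]-DS_1,\quad C_1=d[h]+S_1R,\quad r_1=r[h],\quad \Sigma_1=C_1+C_1^T-DA_1,
\]
and $\cK=R+\ep\cK_1+\ep^2\cK_2+\cdots$, where
\begin{align}
\cK_1&=A_1R+RA_1+r_1-\tfrac12D\Sigma_1,\label{K1}\\
\cK_2&=A_2R+RA_2+A_1RA_1+A_1r_1+r_1A_1+r_2\label{K2}\\
&\quad-\tfrac34\Sigma_1^2+\tfrac12(C_1\Sigma_1+\Sigma_1C_1^T)-\tfrac12(D\Sigma_2+X_h\Sigma_1).\nonumber
\end{align}

Suppose that the orthonormal vectors $p,w$ are tangent to a totally geodesic flat plane. Then \eqref{K1} gives
\begin{equation}\label{L}
\cK_1(w,w)=L\dot H,\qquad
L=\partial_x^2-D\partial_x\partial_p+\tfrac12D^2\partial_p^2,\qquad
L(Du)=\tfrac12D^3\partial_p^2u .
\end{equation}
Here $\partial_x$ and $\partial_p$ are the horizontal and vertical derivatives in the direction $w$. In particular, $Lh$ depends only on the restriction of $h$ to the tangent bundle of the flat.

\section{Cheeger's metric on $S^n\times S^n$}

\subsection{A submersion}
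Let $G=SO(n+1)$. For $v\perp x$, let $v\wedge x$ be the skew map $z\mapsto\la x,z\ra v-\la v,z\ra x$. Normalize the bi-invariant metric so that $|v\wedge x|=|v||x|$. Fix an \emph{irrational} number $t\in(0,1)$, and let
\[
N=S^n\times S^n\times G,
\]
where $G$ carries $t^{-1}$ times this metric. We write a tangent vector at $(x_1,x_2,g)$ as $p=(p_1,p_2,-tBg)$ with $B\in\mathfrak{so}(n+1)$. Then $DB=0$.

The group $G$ acts on all three factors from the left, and \emph{invariant} will always refer to this action. The quotient is $M=S^n\times S^n$, with coordinates $y_j=g^{-1}x_j$. The vector $p$ is horizontal if and only if
\[
B=p_1\wedge x_1+p_2\wedge x_2 .
\]
An invariant Hamiltonian on $N$, restricted to horizontal covectors, defines a Finsler metric on $M$. For $E$ this is Cheeger's metric, which tends to the product metric as $t\to0$.

\begin{lem}[\cite{AD}]\label{oneill}
Let $H$ be an invariant Finsler Hamiltonian on $N$. If $\cK(P,P)>0$ whenever $p$ and $P$ are linearly independent horizontal covectors, then the induced metric on $M$ has positive flag curvature.
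\end{lem}

\begin{proof}
Extend a given flagpole on $M$ to a local geodesic vector field $Y$. The pull-back of its Legendre transform defines a geodesic vector field $\tilde Y$ on $N$. The projection is a Riemannian submersion from the osculating metric $g_{\tilde Y}$ to $g_Y$. Flag curvatures with a geodesic field as pole are sectional curvatures of the osculating metric \cite[Ch.~6]{Sh}. O'Neill's formula now gives the claim.
\end{proof}

\subsection{The flags of zero curvature}
Let $\fF$ be the compact manifold of orthonormal horizontal pairs $(p,w)$, modulo $G$ and the sign of $w$. The sectional curvature of $N$ is the function
\[
K_0(p,w)=|p_1\wedge w_1|^2+|p_2\wedge w_2|^2+\tfrac{t^3}4\,|[B_p,B_w]|^2
\]
on $\fF$. We call two great circles orthogonal if they span orthogonal planes.

\begin{lem}\label{MB}
The zero set $Z$ of $K_0$ is the disjoint union of two compact submanifolds $Z_a$ and $Z_b$. They consist of the flags tangent to products $\Gamma_1\times\Gamma_2$ of great circles which are, respectively, {\rm(a)} orthogonal and {\rm(b)} equal. The Hessian of $K_0$ is positive definite normal to $Z$.
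\end{lem}

\begin{proof}
Identify horizontal vectors with pairs $(p_1,p_2)$. The first two terms of $K_0$ vanish exactly on the planes spanned by vectors $(e_1,0)$ and $(0,e_2)$. The nearby planes are spanned by $(e_1,b_2)$ and $(b_1,e_2)$, with $e_j$ a unit vector and $b_j\perp e_j$ small. On them $K_0$ is comparable to
\[
|b_1|^2+|b_2|^2+|[e_1\wedge x_1,e_2\wedge x_2]|^2 .
\]
Let $\beta_1,\beta_2$ be the principal angles between the planes of $e_1\wedge x_1$ and $e_2\wedge x_2$. The last term equals $\cos^2\beta_1\sin^2\beta_2+\sin^2\beta_1\cos^2\beta_2$. It vanishes only when the planes are equal or orthogonal, and it is comparable to the squared distance from such pairs of planes.
\end{proof}

For $n=2$ the set $Z_a$ is empty. Every flag of $Z$ is tangent to a horizontal totally geodesic flat in $N$, which covers a flat torus $\Gamma_1\times\Gamma_2$ in $M$. Write $p_j=a_je_j$, where $e_j$ is the unit tangent of the $j$th circle. In case (a), orient the circles so that $a_j\ge0$. In case (b), orient them alike and put $m=a_1+a_2$. The angular velocities of $y_1,y_2$ are then
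\begin{equation}\label{omega}
\omega_j=(1+t)a_j\quad\text{in case (a)},\qquad\omega_j=a_j+tm\quad\text{in case (b)} .
\end{equation}

Let $\theta$ be the angle of $p$ in the flat, and call the directions with $a_1a_2=0$ the \emph{axes}. The manifold $Z_b$ is double covered by the product of the circle of directions with the manifold of triples (oriented plane, $y_1$, $y_2$). The part of $Z_a$ off the axes is the product of an open arc of directions with the manifold of orthonormal $4$-frames. On both of these sets a flag is determined by its pole, and the poles form an embedded submanifold. The poles of $Z_a$ and of $Z_b$ form disjoint compact sets.

A function on $Z$ has \emph{weight} $k\in\mathbb Z^2$ if it transforms by the character $k$ under the translations of each torus. We write $\overline f$ for the mean of $f$ over each torus at a fixed direction. By \eqref{L}, $\overline{Lh}=0$ for all invariant $h$.

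\section{The second variation along the flat tori}

\subsection{The function $\cG$}
Let $H_\ep$ be a smooth invariant family with $H_0=E$. Evaluating $\cK$ on horizontal flags gives a function $K_\ep=K_0+\ep K_1+\ep^2K_2+\cdots$ on $\fF$. We have $K_1=L\dot H$ on $Z$.

Choose tubular coordinates $(\zeta,z)$ around $Z$, and write $K_0=\mathcal Q_\zeta(z)+O(|z|^3)$. Where $K_1$ vanishes identically on $Z$, define
\begin{equation}\label{G}
\cG(\zeta)=\lim_{\ep\to0}\ep^{-2}\min_zK_\ep(\zeta,z)
=K_2(\zeta)-\tfrac14\mathcal Q_\zeta^{-1}(\partial_zK_1,\partial_zK_1).
\end{equation}
This is unchanged if $K_\ep$ is multiplied by $1+O(\ep)$, or composed with a smooth family of diffeomorphisms of $\fF$ starting at the identity. So it can be computed in the transported picture of Section 1.2. Adding $\ep^2h_2$ to $H_\ep$ adds $Lh_2$ to $\cG$. Hence $\overline\cG$ depends only on $\dot H$.

\subsection{The mean of $\cG$}
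Let $\tilde Z\subset TN\setminus0$ be the cone of poles of $Z$. Let $\cI$ be the space of smooth functions which vanish on $\tilde Z$ together with their differentials. Call a direction \emph{regular} if it is not an axis and, in case (b), $m\ne0$.

Near a regular pole we extend $a_j$ as $\pm|p_j|$. In case (b) we extend $m$ as $\pm$ the largest singular value of $B$, and we denote the corresponding plane by $\Pi_B$. Put
\[
\fc(p)=\mathbb Rp_1\oplus\mathbb Rp_2\oplus
\begin{cases}\mathfrak{so}(n+1)&\text{in case (a)},\\
\mathfrak{so}(\Pi_B)\oplus\mathfrak{so}(\Pi_B^\perp)&\text{in case (b)},\end{cases}
\qquad\fm(p)=\fc(p)^\perp .
\]
Both spaces are parallel along the geodesic and are preserved by $R$, and $R>0$ on $\fm$. Along a flat, $\fm$ has a parallel orthonormal basis $v_l$ with $Rv_l=\alpha_l(p)^2v_l$, where $\alpha_l$ is a linear form on the flat. For a vector normal to the circle in the $j$th sphere, $\alpha_l=a_j$.

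A \emph{mode} of frequency $\lambda$ is an invariant function $f$ with the following two properties:
\begin{itemize}
\item it depends on $p$ only through $p_1/a_1$, $p_2/a_2$ and, in case (b), $\Pi_B$;
\item $Df-i\lambda f\in\cI$, where $\lambda$ is a real linear combination of $a_1,a_2$ and, in case (b), $m$.
\end{itemize}

\begin{lem}\label{gain}
Fix a flat and a regular direction. Let $\psi$ be a real invariant function with $d\psi(J,P)=\la\gamma,J\ra$ at the poles tangent to the flat with nearby directions. Here $\gamma$ is a vector field along the flat such that
\[
\la\gamma,v_l\ra=\sum_\nu\gamma_{l,\nu}e^{i\nu(x)}
\]
is a finite sum over linear forms $\nu$. Suppose that $\psi\equiv\sum f_\lambda$ modulo $\cI$, a finite sum of conjugate pairs of modes whose frequencies do not vanish at the given direction. Put $u=\sum|\lambda|f_\lambda$. If $\dot H+Du\in\cI$, then $K_1$ vanishes on $Z$ near this torus and direction, and
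\begin{equation}\label{mean}
\overline\cG\ \ge\ \sum_l\ \sum_{|\nu(p)|<|\alpha_l(p)|}
\frac{(\alpha_l^2-\nu^2)^3}{4\alpha_l^2}
\left(\partial_p\frac\nu{\alpha_l}\right)^2|\gamma_{l,\nu}|^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $\overline\cG$ depends only on $\dot H$, we may use the family \eqref{fam} with this $u$, with $h\in\cI$ and with $h_2=0$. Near each $p$, the function $u$ is linear on $\fc(p)$. Hence $S_1$ vanishes on $\fc\times\fc$ in a full neighbourhood of the poles considered. By \eqref{K1}, so does the contribution of $u$ to $\cK_1$.

The flat and its tangent planes lie in $\tilde Z$, so the Hessian of $h$ annihilates $(w,0)$ and $(0,w)$ there, and $X_h=0$ there. It follows from \eqref{K1} that the contribution of $h$ to $\cK_1(P,P)$ vanishes to second order at these flags. In particular $K_1=0$ on $Z$.

Put $\sigma_l=S_1(w,v_l)$, and now let primes denote $D$. On the flat,
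\[
A_1w=-\sum\sigma_l'v_l,\qquad C_1^Tw=\sum\alpha_l^2\sigma_lv_l,\qquad
\Sigma_1w=\sum(\alpha_l^2\sigma_l+\sigma_l'')v_l,
\]
and $Rw=r_1w=0$. Therefore $\cK_1(w,v_l)=-\frac12(3\alpha_l^2\sigma_l'+\sigma_l''')$, and by \eqref{K2}
\[
\cK_2(w,w)=\sum_l\left[\alpha_l^2\sigma_l'^2-\tfrac34(\alpha_l^2\sigma_l+\sigma_l'')^2
+\alpha_l^2\sigma_l(\alpha_l^2\sigma_l+\sigma_l'')\right]-\tfrac12D\Sigma_2(w,w).
\]

The minimum in \eqref{G} is attained at a flag $(p,P)$ within $O(\ep)$ of $\zeta$. Let $P_\fm$ be the component of $P$ in $\fm(p)$. Since $R\ge0$ on $\fc$,
\[
\cK(P,P)\ge R(P_\fm,P_\fm)+2\ep\cK_1(w,P_\fm)+\ep^2\cK_2(w,w)-O(\ep^3).
\]
Completing the square gives
\[
\cG\ge\cK_2(w,w)-\sum_l\alpha_l^{-2}\cK_1(w,v_l)^2 .
\]
Now take the mean over the flat. The term $D\Sigma_2(w,w)$ drops out. A Fourier coefficient $\sigma_{l,\nu}$ of $\sigma_l$ contributes $\alpha_l^4|\sigma_{l,\nu}|^2$ times
\[
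\tau-\tfrac34(1-\tau)^2+(1-\tau)-\tfrac14\tau(3-\tau)^2=\tfrac14(1-\tau)^3,
\qquad\tau=\nu^2/\alpha_l^2 .
\]

It remains to find $\sigma_{l,\nu}$. Drop the index $l$. In the direction $v_l$ we have $J=z_++z_-$, where $z_\pm=\frac12(J\mp iP/\alpha)$ has frequency $\pm\alpha$ under the linearized flow. The differential $d\lambda$ vanishes on $\fm\oplus\fm$. So $du$ is obtained from $d\psi$ by multiplying each component by the modulus of its frequency:
\[
du=\sum_\nu\gamma_\nu e^{i\nu(x)}\left(|\nu+\alpha|\,z_++|\nu-\alpha|\,z_-\right).
\]
The coefficient of $P$ contains the factor $(|\nu+\alpha|-|\nu-\alpha|)/2\alpha$. This factor equals $\nu/|\alpha|$ if $|\nu|<|\alpha|$, and it is locally constant if $|\nu|>|\alpha|$. Differentiating in the direction $w$ gives
\[
|\sigma_\nu|=|\gamma_\nu|\,\left|\partial_p(\nu/\alpha)\right|\quad\text{if }|\nu|<|\alpha|,\qquad
\sigma_\nu=0\quad\text{if }|\nu|>|\alpha| .
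\]
This proves \eqref{mean} when $|\nu|\ne|\alpha_l|$ for all terms. The remaining directions follow by continuity.
\end{proof}

Note that $\partial_p(\nu/\alpha_l)\neq0$ unless the linear forms $\nu$ and $\alpha_l$ are proportional.

\subsection{From the mean to the pointwise value}
Let $f$ have weight $k\ne0$ and be independent of $\theta$, and put $\nu(\theta)=k\cdot\omega$. By \eqref{L},
\begin{equation}\label{Lk}
L(\rho(\theta)f)=(L_k\rho)f,\qquad
L_k\rho=-\tfrac12\nu^3\left(\partial_\theta^2+1\right)\frac\rho\nu .
\end{equation}
The operator $L_k$ has smooth coefficients, and $L_k\rho=-(\partial_\theta\nu)^2\rho$ at the zeros of $\nu$.

\begin{lem}\label{HB}
Let $Z'$ be $Z_b$, or the part of $Z_a$ over a closed arc of directions containing no axis. If $\cG$ is continuous on $Z'$ and $\overline\cG>0$, then $\cG+Lh_2>0$ on $Z'$ for some smooth invariant $h_2$. This $h_2$ can be supported in any given conic neighbourhood of the poles of $Z'$.
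\end{lem}

\begin{proof}
Every smooth function on $Z'$ extends to such an $h_2$. For $Z_b$ we work on the double cover and average at the end. If the claim fails, the Hahn-Banach theorem gives a probability measure $\mu$ on $Z'$ with $\int\cG\,d\mu\le0$ and $\int Lh\,d\mu=0$ for all $h$.

Let $f$ be as in \eqref{Lk}, and let $\mu_f$ be the push-forward of $f\mu$ to the circle of directions. It annihilates the range of $L_k$. On each of the two arcs where $\nu\ne0$, we therefore have
\[
\mu_f=\nu^{-3}(c_1\cos\theta+c_2\sin\theta)\,d\theta .
\]
This has finite mass only if $c_1=c_2=0$. So $\mu_f$ is supported on the two zeros of $\nu$. There $L_k\rho$ can be prescribed, and hence $\mu_f=0$. Thus $\mu$ is invariant under the torus translations, and $\int\cG\,d\mu=\int\overline\cG\,d\mu>0$, a contradiction.
\end{proof}

\section{Perturbations with corners}

The function $\sum|\lambda|f_\lambda$ is not smooth where a frequency vanishes. Fix a smooth even function $\phi$ with $\phi(s)=|s|$ for $|s|\ge1$, and put $\phi_\delta(s)=\delta\phi(s/\delta)$. We call a real function
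\begin{equation}\label{ud}
u_\delta=u^\flat+\sum|p|\,\phi_\delta(s)f
\end{equation}
\emph{admissible} if $u^\flat$ is smooth, invariant and homogeneous of degree one, the sum is finite, and the following conditions hold.
\begin{enumerate}
\item Each $f$ is smooth, invariant and homogeneous of degree zero, with support in a small conic neighbourhood of a compact set of regular poles.
\item There $s|p|$ is a real linear combination of $a_1,a_2$ (and $m$ in case (b)) which does not vanish identically on the flats. Moreover $Df-i\kappa s|p|f\in\cI$ for some real constant $\kappa$.
\item Two terms either have the same $s$ or have disjoint supports.
\item On $Z$, the function $D^3\partial_p^2u_\delta$ is $O(\delta^2)$, and it vanishes outside the zones $|s|<\delta$.
\end{enumerate}
To such a function we attach
\begin{equation}\label{Hed}
H_{\ep,\delta}=(E+\ep h+\ep^2h_2)\circ\Phi_\ep,\qquad
h=-\sum i\kappa|p|^2s\,\phi_\delta(s)f,
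\end{equation}
where $\Phi_\ep$ is the flow of $u^\flat$. Then $\dot H+Du_\delta\in\cI$.

The order of composition in \eqref{Hed} matters. In the transported picture the variable $s$ is conserved by $D$, and $X_h$ barely changes it near $s=0$. So orbits do not run across the corner, where the third derivatives of $h$ are large.

Taking $h_2=0$ and $\delta$ small, we obtain from \eqref{G} a function $\cG$ on the part of $Z$ away from the corners $s=0$. It does not depend on $\delta$, and it is quadratic in the data of \eqref{ud}.

\begin{lem}\label{corner}
The function $\cG$ extends continuously to $Z$. If $\cG+Lh_2>0$ on $Z$, then for $\delta=\ep^{2/3}$ and small $\ep>0$, the Hamiltonian $H_{\ep,\delta}$ induces a Finsler metric of positive flag curvature on $M$. Moreover, $H_{\ep,\delta}\to E$ in $C^2$ on the unit sphere bundle.
\end{lem}

\begin{proof}
We work on $|p|=1$ in the transported picture. Let $\cS^j$ be the space of finite sums of smooth tensors times functions $b_\delta(s)$, where
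\[
|b_\delta^{(l)}|\le C_l(|s|+\delta)^{j-l}\quad\text{for all }l,
\]
and $b_\delta$ is independent of $\delta$ for $|s|\ge\delta$. Then $h\in\cS^2$.

The function $s$ is locally invariant under the isometries of $N$. Hence $\nabla^hs=0$, and $\ell=\nabla^vs$ satisfies $D\ell=0$ and $R\ell=0$. It follows that $D$ preserves each $\cS^j$. It also preserves $\cI$, since $\tilde Z$ is invariant under the flow.

The field $X_h$ is a sum of terms of two kinds: an element of $\cS^1$ times $X_s$, and an element of $\cS^2$ times a smooth field. Since $X_ss=0$, it maps $\cS^j$ into $\cS^{j+1}$. Next, $d[h]$ and $r[h]$ lie in $\cS^1$, and
\[
c[h]\equiv c_0:=-\sum i\kappa\,(s\phi_\delta)''f\,\ell\otimes\ell\pmod{\cS^1}.
\]
The tensor $c_0\in\cS^0$ satisfies $c_0R=Rc_0=0$ and, by condition (2), $Dc_0\in\cS^1+\cS^0\cI$.

All terms of \eqref{K} and \eqref{AC} are therefore bounded uniformly in $\delta$, apart from those in which $X_{h_2}$ differentiates a function $b_\delta$. Each such differentiation costs a factor $1/\delta$ and comes with a factor $\ep^2$. For $\delta\ge\ep$ we get
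\[
\cK=R+\ep\cK_1+\ep^2\cK_2+O(\ep^3/\delta).
\]
Also $A=I+O(\ep)$, so $H_{\ep,\delta}$ is a Finsler Hamiltonian, and it is $O(\ep)$-close to $E$ in $C^2$.

We claim that
\begin{equation}\label{class}
\cK_1,\ \cK_2\in C^\infty+\cS^1+\cS^0\cI,
\end{equation}
where the smooth terms do not depend on $\delta$. To see this, use \eqref{K1}, \eqref{K2} and
\begin{align*}
A_2&=d[h]S_1+S_1d[h]^T+S_1RS_1-DS_2-X_hS_1+c[h_2],\\
\Sigma_2&=C_2+C_2^T+C_1A_1+A_1C_1^T-DA_2-X_hA_1 .
\end{align*}
In each occurrence, $c_0$ is multiplied by $R$, or multiplied by an element of $\cS^1$, or differentiated by $D$ or by $X_h$. This proves \eqref{class}.

The flow $\Phi_\ep$ is smooth, independent of $\delta$, and preserves the set of horizontal covectors. So the transported horizontal flags are the pairs $(p,\Lambda_\ep w)$ with $(p,w)\in\fF$, for a smooth family of linear maps $\Lambda_\ep=I+O(\ep)$. Thus $K_1$ and $K_2$ also have the form \eqref{class}.

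Near the corners, choose the tubular coordinates so that $s$ does not depend on $z$. Then, uniformly in $\delta$,
\[
K_1=K_1(\zeta)+\partial_zK_1(\zeta)\,z+O(|z|^2),\qquad K_2=K_2(\zeta)+O(|z|).
\]
By \eqref{class}, $\partial_zK_1(\zeta)$ and $K_2(\zeta)$ converge uniformly on $Z$ as $\delta\to0$. This gives the continuous extension of $\cG$. By \eqref{L} and condition (4), $K_1(\zeta)=O(\delta^2)$. Using Lemma \ref{MB}, we obtain in a fixed neighbourhood of $Z$
\[
K_\ep\ge\ep^2\left(\min_Z(\cG+Lh_2)-o(1)\right)-O(\ep\delta^2+\ep^3/\delta).
\]
For $\delta=\ep^{2/3}$ the last term is $O(\ep^{7/3})$, so $K_\ep>0$ there. Outside this neighbourhood, $K_\ep=K_0+O(\ep)>0$. Lemma \ref{oneill} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

By Lemma \ref{corner}, it suffices to find an admissible $u_\delta$ and a smooth $h_2$ with $\cG+Lh_2>0$ on $Z$. The poles of $Z_a$ and $Z_b$ are disjoint, so we treat the two sets separately and use cutoff functions.

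Near a regular pole put $\xi_j=x_j-ip_j/a_j\in\mathbb C^{n+1}$, so that $D\xi_j=ia_j\xi_j$. We extend $\la\cdot,\cdot\ra$ complex bilinearly.

\subsection{Orthogonal circles}
The function $\psi_0=\la x_1,x_2\ra$ vanishes on the tori of type (a). It is a sum of modes:
\[
\psi_0=\tfrac12\re\left(\la\xi_1,\xi_2\ra+\la\xi_1,\bar\xi_2\ra\right),
\]
with frequencies $\pm(a_1+a_2)$ and $\pm(a_1-a_2)$. The corresponding function is
\[
u_0=\tfrac12(a_1+a_2)\re\la\xi_1,\xi_2\ra+\tfrac12|a_1-a_2|\re\la\xi_1,\bar\xi_2\ra .
\]
For $|p_1|\ge|p_2|$ it equals $|p_1|\la x_1,x_2\ra-\la p_1,p_2\ra/|p_1|$, and there is a symmetric formula for $|p_2|\ge|p_1|$. So $u_0$ is smooth at the axes. Its only corner is on the diagonal $a_1=a_2$.

With $s=(a_1-a_2)/|p|$ and a cutoff function of $s$, we write $u_0$ in the form \eqref{ud} and round off the corner. The result is admissible. Condition (4) holds because it vanishes at all poles of $Z_a$.

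Let $\cG_0$ be its second variation. The group $SO(n+1)$ acts on $N$ by right translation of $g$. This action preserves $u_0$ and contains the translations of every torus of type (a). Hence $\cG_0=\overline{\cG_0}$.

Apply Lemma \ref{gain}, with $v_l$ a vector in the first sphere which lies in the plane of the second circle. Then $\alpha_l=a_1$, and $\la\gamma,v_l\ra=\la x_2,v_l\ra$ has frequencies $\pm a_2$. This gives a positive term in \eqref{mean} for $a_2<a_1$. By symmetry and continuity,
\begin{equation}\label{G0}
\cG_0\ge c\,|a_1^2-a_2^2|^3\quad\text{on }Z_a,\qquad c>0 .
\end{equation}

To gain positivity on the diagonal, put $Y_j=g^{-1}\xi_j$. Choose distinct integers $q_{lj}\ge1$ for $1\le l,j\le n+1$, and set
\[
f=\re\sum_{l,j}(\bar Y_1)_l^{\,q_{lj}+1}\,(Y_2)_j^{\,q_{lj}},\qquad\psi_1=f\psi_0 .
\]
On each torus the summands have distinct weights $k$ with $k_1+k_2=-1$, and at least one of them is nonzero.

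Since $\la\xi_1,\xi_2\ra$ and $\la\xi_1,\bar\xi_2\ra$ vanish on the tori, $\psi_1$ is a sum of modes. Their frequencies are $\pm a_1\pm a_2\pm k\cdot\omega$. None of these vanishes on the diagonal, because $0<t<1$. Let $u_1$ be the corresponding sum $\sum|\lambda|f_\lambda$, multiplied by a cutoff function of $a_1/a_2$ which equals $1$ near the diagonal. It is smooth and vanishes at the poles of $Z_a$.

For the admissible function obtained from $u_0+\sigma u_1$, where $\sigma$ is a real parameter, we have
\[
\cG=\cG_0+\sigma\cG_1+\sigma^2\cG_2 .
\]
We treat $\cG_2$ and $\cG_1$ in turn.

For $\psi_1$ we have $\gamma=f\nabla\psi_0$. With $v_l$ as above, the form $\nu=a_2+k\cdot\omega$ occurs with a nonzero coefficient for some $k$ with $k_1+k_2=-1$. No cancellation is possible, since $t$ is irrational and so distinct terms give distinct forms. For the same reason $\nu$ is not proportional to $a_1$. On the diagonal, $\nu=-ta_1$, so $|\nu|<a_1$. Lemma \ref{gain} and compactness give $\overline{\cG_2}>0$ over a closed arc $\Delta$ centred at the diagonal. By Lemma \ref{HB}, there is $h''$ with $\cG_2+Lh''>0$ over $\Delta$.

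The right translates of $u_1$ span a finite dimensional space. The isometry $(x_1,x_2,g)\mapsto(-x_1,-x_2,g)$ preserves $u_0$ and changes the sign of $u_1$. Hence $\cG_1$ is a finite sum of functions of weight $k$, with $k_1+k_2$ odd. After shrinking $\Delta$, none of the corresponding forms $k\cdot\omega$ vanishes on it.

We can thus solve the ordinary differential equations given by \eqref{Lk}. We obtain a function $h'$ of finitely many weights, of class $C^2$ in $\theta$ and supported near $\Delta$, with $\cG_1+Lh'=0$ over $\Delta$. Put $h_2=\sigma h'+\sigma^2h''$. Then
\[
\cG+Lh_2=
\begin{cases}\cG_0+\sigma^2(\cG_2+Lh'')&\text{over }\Delta,\\
\cG_0+O(\sigma)&\text{elsewhere.}\end{cases}
\]
By \eqref{G0}, this is positive on $Z_a$ for small $\sigma\ne0$. Positivity persists when $h'$ is replaced by a close smooth approximation.

\subsection{Coincident circles}
Let $\cV_d$ be the space of polynomials $\psi(y_1,y_2)$ of degree at most $d$ with $\psi(-y_1,-y_2)=-\psi(y_1,y_2)$. On a torus of type (b) in a plane $\Pi$, let $\gamma^j$ be the component in $\Pi^\perp$ of the gradient of $\psi$ with respect to $y_j$. Its Fourier coefficients $\gamma^j_k$ have $k_1+k_2$ even.

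\medskip\noindent\emph{Step 1: the choice of $\psi$.}
Call $\psi$ \emph{good} at $(\Pi,\theta)$ if
\begin{equation}\label{good}
\gamma_k^j\ne0\quad\text{for some $j$ and some $k\ne0$ with }|k\cdot\omega|<|a_j| .
\end{equation}
This is an open condition. Since $t$ is irrational, $k\cdot\omega$ is not proportional to $a_j$. So \eqref{good} gives a strictly positive term in \eqref{mean}.

Take $v\in\Pi^\perp$ and multiply $\la v,y_j\ra$ by an even polynomial. In this way we can make $\la\gamma^j,v\ra$ any real trigonometric polynomial whose weights satisfy $k_1+k_2\in2\mathbb Z$ and $|k_1|+|k_2|<d$.

For each direction with $a_j\ne0$, infinitely many such $k$ satisfy $|k\cdot\omega|<|a_j|$, by Dirichlet's approximation theorem. By compactness, for large $d$ the failure of \eqref{good} imposes at least $2n$ independent linear conditions on $\psi\in\cV_d$, locally uniformly in $(\Pi,\theta)$. These pairs form a manifold of dimension $2n-1$. By Sard's theorem, almost every $\psi\in\cV_d$ is good everywhere.

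Near the axes we need a special polynomial. Let $T_q$ be the Chebyshev polynomial of degree $q\ge2$, and put
\[
\cV'=T_q(\la y_1,y_2\ra)\,\cV_q\subset\cV_{3q}.
\]
On each torus, the first factor has weights $\pm(q,-q)$ and zero normal derivative. So for $\psi\in\cV'$ we have
\begin{equation}\label{nolow}
\gamma^j_k=0\quad\text{whenever }|k_1|+|k_2|\le2 .
\end{equation}
On the other hand, $\cV'$ realizes all even weights at $\ell^1$-distance less than $q$ from $\pm(q,-q)$.

On the axis $a_2=0$, the inequality in \eqref{good} reads $|k_1+t(k_1+k_2)|<1$. For each even $l>0$ it has a solution $k=(tl,-(1+t)l)+O(1)$ with $k_1+k_2=-l$. This solution lies within distance less than $q$ of $(q,-q)$ when
\[
\frac q{1+2t}+O(1)\le l\le\frac q{1+t}-O(1).
\]
The number of such $l$ tends to infinity with $q$. The other axis is symmetric. By Sard's theorem again, for large $q$ there is $\psi'\in\cV'$ which is good for all $\Pi$ at the axes, and hence near them. We fix $\psi'$, and we fix a large $d\ge3q$.

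\medskip\noindent\emph{Step 2: the modes.}
Near a regular pole, let $\pi$ be the spectral projection of $B$ for the eigenvalue $im$, and let $\pi_0=1-\pi-\bar\pi$. Put
\[
Y_j=g^{-1}\pi\xi_j,\qquad W_j=g^{-1}\pi_0\xi_j .
\]
Then $DY_j=i(a_j+tm)Y_j$. Both $W_j$ and $B\pi_0$ vanish on $\tilde Z$, so $DW_j-ia_jW_j\in\cI$.

The vector $\xi_j$ is isotropic, and on $\tilde Z$ it spans the isotropic image of $\pi$. Hence $\bar\pi\xi_j\in\cI$. So $y_j\equiv\re(Y_j+W_j)$, and
\[
\psi\equiv\psi(\re Y)+\sum_j\la\partial_{y_j}\psi(\re Y),\re W_j\ra\pmod\cI .
\]
Expanding in monomials, we write $\psi\equiv\sum f_\lambda$ as a finite sum of modes. The first term gives frequencies $k\cdot\omega$ with $k_1+k_2$ odd. The others give frequencies $k\cdot\omega\pm a_j$ with $k_1+k_2$ even. Thus every frequency has the form
\[
\lambda=l_1a_1+l_2a_2+t\,l_0m,\qquad l_0,l_1,l_2\in\mathbb Z,\quad l_1+l_2\text{ odd},
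\]
with $l_0=k_1+k_2$. Since $t$ is irrational and $l_1\ne l_2$, we have three facts.
\begin{itemize}
\item Two frequencies which vanish in the same direction on the flat have proportional triples $(l_0,l_1,l_2)$.
\item No frequency vanishes in the direction $m=0$.
\item The only frequencies which vanish on an axis are $\pm a_1$ and $\pm a_2$. Their modes vanish on $\tilde Z$ and involve only weights with $|k_1|+|k_2|\le2$. By \eqref{nolow}, they lie in $\cI$ when $\psi\in\cV'$.
\end{itemize}

\medskip\noindent\emph{Step 3: the admissible function.}
Choose $\eta>0$ so small that the zones of directions $\{|\lambda|\le\eta|p|\}$ are disjoint for non-proportional frequencies and avoid $m=0$. Then only the zones of $\pm a_1,\pm a_2$ meet the axes. We also require $\psi'$ to be good throughout these \emph{axial} zones. For $\psi\in\cV_d$ put
\[
u^\eta=|p|\,\phi_\eta\left(-iD/|p|\right)\psi .
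\]

The translates of $\psi$ under the isometries of $N$ span a finite dimensional space. So $u^\eta$ is given by the functional calculus of a Hermitian matrix depending linearly on $p/|p|$, and it is smooth at all directions. It is also the convolution of $\psi$ along the flow with a Schwartz kernel, and the linearized flow grows at most linearly. Hence at regular directions
\[
u^\eta\equiv\sum|p|\,\phi_\eta(\lambda/|p|)f_\lambda\pmod\cI .
\]

For each non-axial zone choose one function $s$, so that the frequencies vanishing there are $\lambda=\kappa s|p|$. Define
\[
u_\delta=u^\eta+\sum_{\lambda\ne\pm a_1,\pm a_2}
\chi_\lambda\,|p|\left(|\kappa|\phi_\delta(s)-\phi_\eta(\kappa s)\right)f_\lambda .
\]
Here $\chi_\lambda$ is a cutoff function which near $\tilde Z$ depends only on $s$. It equals $1$ on the zones in question, and it is supported in a slightly larger zone near $\tilde Z$.

Conditions (1)--(3) are clear. On $\tilde Z$ itself,
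\[
u_\delta=\sum|\kappa||p|\phi_\delta(s)f_\lambda ,
\]
because the modes of frequency $\pm a_j$ vanish there. The second derivative $\partial_p^2$ of each term is $O(1/\delta)$ and is supported in $|s|\le\delta$, while $D^3$ multiplies it by $(i\lambda)^3=O(\delta^3)$. This proves condition (4).

\medskip\noindent\emph{Step 4: positivity.}
Let $\cG_\psi$ be the resulting continuous function on $Z_b$. It is quadratic in $\psi$. At regular directions away from the corners, and for small $\delta$, we have $u_\delta\equiv\sum|\lambda|f_\lambda$ modulo $\cI$ in two cases: outside the axial zones for every $\psi$, and also inside them for $\psi\in\cV'$. So \eqref{mean} holds there.

The term of \eqref{mean} given by \eqref{good} is continuous in the direction, and $\overline{\cG_\psi}$ is continuous by Lemma \ref{corner}. Hence:
\begin{itemize}
\item $\overline{\cG_{\psi'}}>0$ on the closed axial zones;
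\item $\overline{\cG_\psi}>0$ outside the axial zones if $\psi$ is good everywhere.
\end{itemize}
The first inequality persists for all $\psi\in\cV_d$ close to $\psi'$. By Step 1 we can choose such a $\psi$ that is good everywhere. Then $\overline{\cG_\psi}>0$ on all of $Z_b$, and Lemma \ref{HB} provides $h_2$ with $\cG_\psi+Lh_2>0$.

\subsection{Conclusion}
Add the data of Sections 5.1 and 5.2, cut off to disjoint neighbourhoods of the poles of $Z_a$ and $Z_b$. Then $\cG+Lh_2>0$ on $Z$. By Lemma \ref{corner}, there are Finsler metrics of positive flag curvature on $S^n\times S^n$ converging in $C^2$ to Cheeger's metric. Since $t$ can be arbitrarily small, Theorem \ref{main} follows. For odd $n$ we have $\chi(S^n\times S^n)=\chi(S^n)^2=0$, which gives the corollary. \qed

\begin{remark}
The function $|D|\psi$ is even in $p$, so the first variation $-D|D|\psi$ of the Hamiltonian is odd. The construction therefore says nothing about reversible Finsler metrics, and in particular nothing about Hopf's questions for Riemannian metrics. It also leaves open the sign of $\chi(M)$ in the dimensions $4k\ge8$, and whether $\chi(M)$ can be negative.
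\end{remark}

\end{document}
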